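\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand\Aff{{\mathbb A}}
\newcommand\CC{{\mathbb C}}
\newcommand\KK{{\mathbb K}}
\newcommand\LL{{\mathbb L}}
\newcommand\PP{{\mathbb P}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\TT{{\mathbb T}}
\newcommand\init{\operatorname{in}}

\begin{document}

\title{On unirational Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Klein hypersurface of dimension $n$ and degree $d\ge 3$ is unirational over $\QQ$ whenever $d\le n+1$. Thus, smooth unirational hypersurfaces exist throughout the Fano range. We also construct smooth unirational complete intersections whose dimension is polynomial in the sum of the degrees.
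\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with smooth hypersurfaces $X\subseteq\PP_{n+1}$ of degree $d$ over a field $\KK$ of characteristic zero. One calls $X$ \emph{unirational over $\KK$} if there is a dominant rational map, defined over $\KK$, from some projective space to $X$. This forces $X$ to be Fano, which means $d\le n+1$. We treat the existence problem: for which pairs $(n,d)$ in the Fano range is there a smooth unirational hypersurface?

For small degrees, much is known. A smooth cubic of dimension at least two is unirational as soon as it has a rational point~\cite{Ko02}. B.~Segre found a smooth unirational quartic threefold~\cite{Se}, which became a counterexample to the L\"uroth problem through the work of Iskovskikh and Manin~\cite{IM}. Further quartics are given in~\cite{Ma}, and quintics of dimension at least six in~\cite{CMM08}.

For arbitrary degree, the known results require a very large dimension. Morin~\cite{Mo} proved that the general complex hypersurface is unirational for $n\gg d$, and Harris, Mazur and Pandharipande~\cite{HMP} extended this to all smooth ones. Beheshti and Riedl~\cite{BR} showed that $n\ge 2^{d!}$ suffices. For the general hypersurface, Cheng~\cite{Ch} obtained a smaller bound, which is doubly exponential in~$d$. At the other end of the Fano range, the very general hypersurface of large degree $d=n+1$ is a standard candidate for a non-unirational Fano variety; see~\cite{BS}. To our knowledge, no smooth unirational hypersurface with $d=n+1\ge 5$ has been known in characteristic zero, nor any series of examples with $d\to\infty$ and $n$ polynomial in~$d$.

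Our main result settles the existence problem for all $n$ and $d$.

\begin{theorem}\label{thm:main}
Let $d\ge 3$ and $n\ge 1$. Then the Klein hypersurface
$$
X_{n,d}\ :=\ V\bigl(T_1^{d-1}T_2+T_2^{d-1}T_3+\ldots+T_{n+2}^{d-1}T_1\bigr)\ \subseteq\ \PP_{n+1}
$$
is smooth, and it is unirational over $\QQ$ if and only if $d\le n+1$ holds. In particular, over every field of characteristic zero, there is a smooth unirational hypersurface of dimension $n$ and degree $d$ for all $d\le n+1$.
\end{theorem}

The same proof applies to whole families of hypersurfaces; see Proposition~\ref{prop:family}. We note two consequences. The first one extends Segre's example to all dimensions.

\begin{corollary}\label{cor:rigid}
For every $n\ge 3$, the hypersurface $X_{n,n+1}$ is unirational over $\QQ$, has a Zariski dense set of rational points and is birationally superrigid over $\CC$.
\end{corollary}

\begin{corollary}\label{cor:section}
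Over a field $\KK$ of characteristic zero, every smooth projective hypersurface of degree $d\ge 3$ is a linear section of codimension $d+1$ of a smooth hypersurface which is unirational over $\KK$.
\end{corollary}

General complete intersections of fixed multidegree are again unirational in sufficiently high dimension~\cite{PS}. Here we obtain examples in a polynomial range.

\begin{theorem}\label{thm:ci}
Let $d_1,\ldots,d_c\ge 2$ and set $m:=1+(d_1-2)+\ldots+(d_c-2)$. Then, for every $N\ge c(c+1)m+c-1$, there is a smooth complete intersection of multidegree $(d_1,\ldots,d_c)$ in $\PP_N$ which is unirational over $\QQ$.
\end{theorem}

The proof of Theorem~\ref{thm:main} combines two classical ideas. The first one is to take lines having contact of order $d-1$ with $X$ and to pass to the residual intersection point. This is how Segre treats his quartic. In higher degree, such highly tangent lines occur in the work of Roitman~\cite{Ro} on zero-cycles, and they are the basis of~\cite{Ch}. The second idea is to use the monomials of an equation as coordinates on a torus, as done by Shioda~\cite{Sh} for Delsarte surfaces and by Koll\'ar~\cite{Ko08} and Esser~\cite{Es} to produce rational weighted hypersurfaces. Our observation is that, for a chain of monomials, all the contact conditions become linear in these coordinates. Thus, they can be solved in one step, and no induction on the degree is needed. The method depends on the shape of the equation and gives no information on the general hypersurface.

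The article is organized as follows. In Section~\ref{sec:2}, we introduce chain hypersurfaces and construct an explicit parametrization for them; see Theorem~\ref{thm:chain}. The proofs of these statements are given in Section~\ref{sec:3}. In Section~\ref{sec:4}, we deduce Theorem~\ref{thm:main} and its corollaries. Section~\ref{sec:5} deals with cyclic covers and complete intersections and contains the proof of Theorem~\ref{thm:ci}.

\tableofcontents

\section{Chain hypersurfaces and their tangent lines}\label{sec:2}

Here we present a class of hypersurfaces of degree $d$ in $\PP_d$, together with a rational family of highly tangent lines. The Klein quartic threefold serves as an illustration; see Examples~\ref{ex:1} and~\ref{ex:2}.

Throughout, $\KK$ is a field of characteristic zero with algebraic closure $\overline{\KK}$. Points of varieties are $\overline{\KK}$-valued unless stated otherwise. We write $\TT^k\subseteq\Aff^k$ for the standard torus and $\bar X$ for the affine cone over an embedded projective variety $X$.

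\begin{construction}\label{constr:chain}
Fix an integer $d\ge 3$, a tuple $a=(a_1,\ldots,a_d)$ of elements of $\KK^*$ and a linear form $\ell\in\KK[T_1,\ldots,T_{d+1}]$. The associated \emph{chain hypersurface} is $Y(a,\ell):=V(F)\subseteq\PP_d$, where
$$
F\ :=\ a_1T_1^{d-1}T_2+\ldots+a_dT_d^{d-1}T_{d+1}+T_{d+1}^{d-1}\,\ell .
$$
\end{construction}

\begin{example}\label{ex:1}
For $d=4$, $a=(1,1,1,1)$ and $\ell=T_1$, we obtain the Klein quartic threefold
$$
X_{3,4}\ =\ V(T_1^3T_2+T_2^3T_3+T_3^3T_4+T_4^3T_5+T_5^3T_1)\ \subseteq\ \PP_4 .
$$
\end{example}

\begin{proposition}\label{prop:geometry}
Let $Y=Y(a,\ell)$ be a chain hypersurface. Then the following holds over $\overline{\KK}$.
\begin{enumerate}
\item $Y$ is smooth along $V(T_{d+1})$, has only finitely many singular points and is integral.
\item The union of the lines contained in $Y$ is a proper closed subset of $Y$.
\end{enumerate}
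\end{proposition}

The first $d$ terms of $F$ are part of a coordinate system on the torus.

\begin{construction}\label{constr:coord}
In the setting of Construction~\ref{constr:chain}, consider the map
$$
\pi\colon \TT^{d+1}\to\TT^d,\qquad x\mapsto (a_1x_1^{d-1}x_2,\ldots,a_dx_d^{d-1}x_{d+1}).
$$
Then $x\mapsto(\pi(x),x_1)$ is an isomorphism $\TT^{d+1}\to\TT^d\times\TT^1$ of varieties over $\KK$. Its inverse sends $(y,s)$ to the point $x(y,s)$ given recursively by
$$
x_1:=s,\qquad x_{i+1}:=\frac{y_i}{a_ix_i^{d-1}},\quad i=1,\ldots,d.
$$
\end{construction}

\begin{proposition}\label{prop:onto}
Let $Y=Y(a,\ell)$ with $\ell\ne 0$. Then $\pi(\bar Y\cap\TT^{d+1})$ contains every point $y\in\TT^d$ with $y_1+\ldots+y_d\ne 0$.
\end{proposition}

If we replace $x_i$ with $x_i(1+\mu_it)$ for $i\le d$ and keep $x_{d+1}$, then each coordinate of $\pi(x)$ gets multiplied by a polynomial in $t$ that depends only on $\mu$. The next construction solves the linear system saying that the sum of the resulting expressions has degree at most one in $t$.

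\begin{construction}\label{constr:matrix}
Consider variables $S_1,\ldots,S_d$ and set $S_{d+1}:=0$. For $i=1,\ldots,d$, expand
$$
(1+S_it)^{d-1}(1+S_{i+1}t)\ =\ 1+\sum_{j=1}^d q_{ji}\,t^j .
$$
Explicitly, the coefficients are
$$
q_{ji}\ =\ \binom{d-1}{j}S_i^j+\binom{d-1}{j-1}S_i^{j-1}S_{i+1}.
$$
Let $A$ be the $(d-1)\times d$ matrix with the entries $q_{ji}$, where the rows are indexed by $j=2,\ldots,d$ and the columns by $i=1,\ldots,d$. Write $A_i$ for $A$ without its $i$-th column and set
$$
w_i:=(-1)^i\det(A_i),\qquad w:=(w_1,\ldots,w_d),\qquad B:=\Aff^d\setminus V(w_1\cdots w_d).
$$
By Cramer's rule, we have $A\cdot w=0$.
\end{construction}

\begin{example}\label{ex:2}
For the quartic of Example~\ref{ex:1}, the matrix is
$$
A=\begin{bmatrix}
3S_1^2+3S_1S_2&3S_2^2+3S_2S_3&3S_3^2+3S_3S_4&3S_4^2\\
S_1^3+3S_1^2S_2&S_2^3+3S_2^2S_3&S_3^3+3S_3^2S_4&S_4^3\\
S_1^3S_2&S_2^3S_3&S_3^3S_4&0
\end{bmatrix}.
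$$
Give $S_1,\ldots,S_4$ the weights $8,4,2,1$. Then the monomials of highest weight in $w_1,\ldots,w_4$ are
$$
S_2^3S_3^4S_4^2,\qquad S_1^3S_2S_3^3S_4^2,\qquad S_1^3S_2^4S_4^2,\qquad S_1^3S_2^4S_3^2 .
$$
The three quotients of consecutive ones are algebraically independent. This is the reason behind the following statement.
\end{example}

\begin{proposition}\label{prop:dominant}
The set $B$ is non-empty, and the following morphism is dominant:
$$
B\times\TT^1\ \to\ \TT^d,\qquad (\mu,\varrho)\ \mapsto\ \varrho\, w(\mu).
$$
\end{proposition}

We are ready to write down the parametrization.

\begin{construction}\label{constr:psi}
Let $Y=Y(a,\ell)$ be a chain hypersurface and set $Z:=B\times\TT^2$. With a point $z=(\mu,\varrho,s)\in Z$, we associate
$$
x:=x(\varrho\, w(\mu),s)\ \in\ \TT^{d+1},\qquad
v:=(\mu_1x_1,\ldots,\mu_dx_d,0)\ \in\ \Aff^{d+1}.
$$
Setting $\mu_{d+1}:=0$, we obtain
$$
F(x+tv)\ =\ \varrho\sum_{i=1}^d w_i(\mu)(1+\mu_it)^{d-1}(1+\mu_{i+1}t)
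+x_{d+1}^{d-1}\bigl(\ell(x)+t\,\ell(v)\bigr).
$$
Because of $A\cdot w=0$, the coefficients of $t^2,\ldots,t^d$ vanish. Thus, we have
\begin{equation}\label{eq:linear}
F(x+tv)=F(x)+b(z)\,t,\qquad
b(z):=\varrho\sum_{i=1}^d q_{1i}(\mu)w_i(\mu)+x_{d+1}^{d-1}\ell(v).
\end{equation}
On the open set $Z_b\subseteq Z$ where $b$ does not vanish, this yields a morphism defined over~$\KK$:
$$
\psi\colon Z_b\ \to\ \bar Y,\qquad z\ \mapsto\ x-\frac{F(x)}{b(z)}\,v .
$$
\end{construction}

\begin{theorem}\label{thm:chain}
If $\ell\ne0$ holds, then $Z_b$ is non-empty and $\psi\colon Z_b\to\bar Y$ is dominant. Moreover, every chain hypersurface $Y(a,\ell)$ is unirational over $\KK$.
\end{theorem}

\begin{remark}
Equation~\eqref{eq:linear} says that the line through $[x]$ and $[v]$ has contact of order at least $d-1$ with $Y$ at the point $[v]\in Y\cap V(T_{d+1})$. The map $\psi$ picks the residual intersection point of this line with $Y$.
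\end{remark}

\section{Proofs for Section~\ref{sec:2}}\label{sec:3}

We first verify the three propositions, which are independent of each other, and then combine them to obtain Theorem~\ref{thm:chain}.

\begin{proof}[Proof of Proposition~\ref{prop:geometry}]
We begin with (i). Let $x\in\Aff^{d+1}$ be a common zero of the partial derivatives of $F$ with $x_{d+1}=0$. Since $d\ge3$ holds, the differential of $T_{d+1}^{d-1}\ell$ vanishes at $x$. Hence we have
$$
\frac{\partial F}{\partial T_{d+1}}(x)=a_dx_d^{d-1},\qquad
\frac{\partial F}{\partial T_i}(x)=a_{i-1}x_{i-1}^{d-1}+(d-1)a_ix_i^{d-2}x_{i+1},
$$
where $2\le i\le d$. The first equation gives $x_d=0$, and by the second one, $x_i=0$ implies $x_{i-1}=0$. Thus $x=0$ holds. So, the singular locus of $Y$ misses a hyperplane and is therefore finite. A hypersurface in $\PP_d$ that is not integral has a singular locus of dimension at least $d-2\ge1$. Consequently, $Y$ is integral.

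We come to (ii). The lines on $Y$ are parametrized by a projective scheme, and so their union is closed. Suppose that it equals $Y$. Then there is an irreducible projective variety $\Phi$ of lines sweeping out $Y$. As $Y$ has only finitely many singular points, one of the following two cases occurs.

\smallskip\noindent
\emph{Case 1:} The general line $C\in\Phi$ lies in the smooth locus of $Y$. The evaluation map from the universal line over $\Phi$ to $Y$ is dominant and hence generically smooth. Therefore, the global sections of the normal bundle $N_{C/Y}$ generate it at a general point of $C$. This implies $\deg N_{C/Y}\ge0$. On the other hand, the exact sequence
$$
0\to N_{C/Y}\to\mathcal O_C(1)^{\oplus(d-1)}\to\mathcal O_C(d)\to 0
$$
shows $\deg N_{C/Y}=-1$; a contradiction.

\smallskip\noindent
\emph{Case 2:} All lines of $\Phi$ pass through one singular point $[p]\in Y$. Then the form $G:=\sum p_i\,\partial F/\partial T_i$ vanishes on $Y$. As $F$ is irreducible of degree $d$, we obtain $G=0$. The only term of $F$ divisible by $T_d^{d-1}$ is $a_dT_d^{d-1}T_{d+1}$. Hence, the coefficient of $T_d^{d-1}$ in $G$ equals $a_dp_{d+1}$. We conclude $p_{d+1}=0$, which contradicts~(i).
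\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:onto}]
Fix $y$ and set $e_i:=(1-d)^{i-1}$. By the recursion of Construction~\ref{constr:coord}, the $i$-th coordinate of $x(y,s)$ is $c_is^{e_i}$ with a non-zero constant $c_i$ that does not depend on $s$. Writing $\ell=\sum\ell_iT_i$, we obtain
$$
F(x(y,s))\ =\ y_1+\ldots+y_d+c_{d+1}^{d-1}\sum_{i=1}^{d+1}\ell_ic_i\,s^{(d-1)e_{d+1}+e_i}.
$$
Because of
$$
|e_1|<\ldots<|e_{d+1}|<(d-1)|e_{d+1}|,
$$
the exponents in the last sum are non-zero and pairwise distinct. Thus, $F(x(y,s))$ is a Laurent polynomial in $s$ with at least two terms, and so it has a zero $s\in\overline{\KK}^*$. The corresponding point $x(y,s)$ lies in $\bar Y\cap\TT^{d+1}$ and is mapped to $y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dominant}]
Give $S_i$ the weight $2^{d-i}$ for $i=1,\ldots,d$. For a non-zero polynomial $g$, let $\init(g)$ be the sum of its terms of highest weight, and extend this multiplicatively to non-zero rational functions. We have $q_{dd}=0$. For all other entries of $A$, the form $\init(q_{ji})$ is a non-zero scalar multiple of the monomial
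$$
u_{ji}\ :=\ \begin{cases}S_i^j,& 2\le j\le d-1,\\ S_i^{d-1}S_{i+1},& j=d.\end{cases}
$$
The weight of $u_{ji}$ is $\gamma_j2^{d-i}$, where $\gamma_j:=j$ for $j<d$ and $\gamma_d:=d-\frac12$. Observe that $\gamma_2<\ldots<\gamma_d$ holds.

Consider a maximal minor of $A$ with the columns $k_1<\ldots<k_{d-1}$. The summands of its Leibniz expansion correspond to the bijections $\sigma$ from $\{1,\ldots,d-1\}$ to $\{2,\ldots,d\}$. The summand of $\sigma$ is zero or has highest weight
$$
\gamma_{\sigma(1)}2^{d-k_1}+\ldots+\gamma_{\sigma(d-1)}2^{d-k_{d-1}} .
$$
By the rearrangement inequality, this number is maximal precisely for the bijection $\sigma(l)=d+1-l$. The corresponding summand does not involve $q_{dd}$, because we have $k_1\le2<d$. Hence the minor is non-zero and, up to a non-zero scalar, its initial form is
$$
u_{d,k_1}\,u_{d-1,k_2}\cdots u_{2,k_{d-1}} .
$$
In particular, $B$ is non-empty.

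Now set $f_i:=w_{i+1}/w_i$ for $i=1,\ldots,d-1$. The column lists of $A_{i+1}$ and $A_i$ differ only at the $i$-th place, where they have the entries $i$ and $i+1$, respectively. Thus, up to non-zero scalars, we obtain
$$
\init(f_1)=\frac{S_1^{d-1}}{S_2^{d-2}S_3},\qquad
\init(f_i)=\Bigl(\frac{S_i}{S_{i+1}}\Bigr)^{d+1-i},\quad i=2,\ldots,d-1 .
$$
The exponent vectors of these Laurent monomials are in echelon form and hence linearly independent. Consequently, the products $f_1^{\nu_1}\cdots f_{d-1}^{\nu_{d-1}}$ have, up to scalars, pairwise distinct Laurent monomials as their initial forms. In a non-trivial linear combination of such products, the initial forms of highest weight therefore cannot cancel. So, $f_1,\ldots,f_{d-1}$ are algebraically independent over $\overline{\KK}$. This means that $\mu\mapsto[w(\mu)]$ is a dominant map $B\to\PP_{d-1}$, which is equivalent to the claim.
\end{proof}

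\begin{proof}[Proof of Theorem~\ref{thm:chain}]
Assume $\ell\ne0$. By Proposition~\ref{prop:dominant}, there is a dense open subset $V\subseteq\TT^d$ all of whose points are of the form $\varrho\,w(\mu)$ with $(\mu,\varrho)\in B\times\TT^1$. Consider the two sets
$$
\{x\in\bar Y\cap\TT^{d+1};\ \pi(x)\in V\},\qquad
\{x\in\bar Y\setminus\{0\};\ [x]\text{ lies on no line of }Y\}.
$$
They are open in $\bar Y$ and non-empty by Propositions~\ref{prop:onto} and~\ref{prop:geometry}~(ii). As $\bar Y$ is irreducible, their intersection $W$ is dense in $\bar Y$.

We show that every $x\in W$ lies in the image of $\psi$. Write $\pi(x)=\varrho\,w(\mu)$ and set $z:=(\mu,\varrho,x_1)$. Then $x$ is the point associated with $z$ in Construction~\ref{constr:psi}. Since $w(0)=0$ holds, we have $\mu\ne0$ and thus $v\ne0$. Together with $v_{d+1}=0\ne x_{d+1}$, this shows that $[x]$ and $[v]$ span a line. If $b(z)$ were zero, then this line would be contained in $Y$ by~\eqref{eq:linear}, contrary to $x\in W$. Hence we have $z\in Z_b$, and $F(x)=0$ gives $\psi(z)=x$.

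Thus, $Z_b$ is a non-empty open subset of $\Aff^{d+2}$ and $\psi$ is dominant. Composing $\psi$ with $\bar Y\dashrightarrow Y$ shows that $Y$ is unirational over $\KK$. In the remaining case $\ell=0$, the irreducible polynomial $F$ has degree one in $T_{d+1}$, and so $Y$ is even rational over~$\KK$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:4}

Theorem~\ref{thm:chain} is valid over any field of characteristic zero. Applying it over rational function fields, we pass from $d=n+1$ to the whole Fano range.

\begin{lemma}\label{lem:affine}
Let $d\ge3$ and $a_1,\ldots,a_d\in\KK^*$. For $r\ge0$ and arbitrary polynomials $g_1,\ldots,g_d,h\in\KK[U_1,\ldots,U_r]$, set
$$
f\ :=\ \sum_{i=1}^{d-1}a_iT_i^{d-1}T_{i+1}+a_dT_d^{d-1}+\sum_{i=1}^dg_iT_i+h .
$$
Then $V(f)\subseteq\Aff^{d+r}$ is geometrically integral and unirational over $\KK$.
\end{lemma}

\begin{proof}
Over $\LL:=\KK(U_1,\ldots,U_r)$, the polynomial $f$ defines the chart $T_{d+1}=1$ of the chain hypersurface $Y(a,\ell)$ with $\ell=g_1T_1+\ldots+g_dT_d+hT_{d+1}$. By Proposition~\ref{prop:geometry}, it is irreducible over $\overline{\KK}(U_1,\ldots,U_r)$. One of its coefficients is the constant $a_1$. So, by Gau\ss' lemma, $f$ is irreducible in the polynomial ring over $\overline{\KK}$ in all the variables $T_i$ and $U_j$.

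The function field of $V(f)$ over $\KK$ equals that of $Y(a,\ell)$ over $\LL$. By Theorem~\ref{thm:chain}, the latter embeds into a finitely generated purely transcendental extension of $\LL$, and this is also such an extension of $\KK$.
\end{proof}

\begin{proposition}\label{prop:family}
Let $3\le d\le n+1$ and $a_1,\ldots,a_d\in\KK^*$. Moreover, let $g_1,\ldots,g_d$ be forms of degree $d-1$ and $h$ a form of degree $d$ in $\KK[T_{d+1},\ldots,T_{n+2}]$, each of them possibly zero. Then the hypersurface
$$
V\Bigl(\,\sum_{i=1}^{d}a_iT_i^{d-1}T_{i+1}+\sum_{i=1}^dg_iT_i+h\Bigr)\ \subseteq\ \PP_{n+1}
$$
is geometrically integral and unirational over $\KK$.
\end{proposition}

\begin{proof}
The equation is not divisible by $T_{d+1}$, and Lemma~\ref{lem:affine} applies to the chart $T_{d+1}=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We check smoothness, reading indices modulo $n+2$. A common zero $x$ of the partial derivatives satisfies
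\begin{equation}\label{eq:klein}
x_{i-1}^{d-1}+(d-1)x_i^{d-2}x_{i+1}=0\qquad\text{for all } i.
\end{equation}
Set $y_i:=x_i^{d-1}x_{i+1}$. Multiplying~\eqref{eq:klein} by $x_i$ gives $y_{i-1}=(1-d)y_i$. It follows that $y_1=(1-d)^{n+2}y_1$ and hence $y_1=0$. So, one of the coordinates of $x$ vanishes. By~\eqref{eq:klein}, $x_i=0$ implies $x_{i-1}=0$, and we arrive at $x=0$. Thus, $X_{n,d}$ is smooth.

If $d\le n+1$ holds, then $X_{n,d}$ is unirational over $\QQ$ by Proposition~\ref{prop:family}, applied with $a_1=\ldots=a_d=1$ and
$$
g_1=T_{n+2}^{d-1},\qquad g_2=\ldots=g_d=0,\qquad h=\sum_{i=d+1}^{n+1}T_i^{d-1}T_{i+1}.
$$
If $d\ge n+2$ holds, then $X_{n,d}$ carries a non-zero regular $n$-form by adjunction. In characteristic zero, this excludes unirationality. The last assertion follows by extending the base field, the cases $d\le2$ being covered by hyperplanes and split quadrics.
\end{proof}

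\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
Unirationality over $\QQ$ is Theorem~\ref{thm:main}, and it implies density of the rational points. By~\cite{dF}, every smooth complex hypersurface of degree $n+1$ in $\PP_{n+1}$ with $n\ge3$ is birationally superrigid.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:section}]
Write the given hypersurface as $V(h)$ with a form $h$ in variables $T_{d+2},\ldots,T_{n+2}$, and consider
$$
X\ :=\ V(T_1^{d-1}T_2+\ldots+T_d^{d-1}T_{d+1}+T_{d+1}^{d-1}T_1+h)\ \subseteq\ \PP_{n+1}.
$$
The equation is a sum of two non-singular forms in disjoint sets of variables. Hence $X$ is smooth. It is unirational over $\KK$ by Proposition~\ref{prop:family}, and its intersection with $V(T_1,\ldots,T_{d+1})$ is $V(h)$.
\end{proof}

\section{Beyond hypersurfaces}\label{sec:5}

We conclude with two other classes of Fano varieties. The first one consists of cyclic covers of projective space; compare~\cite{CMM02} for double covers of fixed degree and large dimension.

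\begin{corollary}
Let $3\le d\le n+1$ and let $k\ge2$ divide $d$. Then the $k$-fold cyclic cover of $\PP_{n+1}$ branched along $X_{n,d}$ is smooth and unirational over $\QQ$.
\end{corollary}

\begin{proof}
The cover is smooth because $X_{n,d}$ is. Over the chart $T_{d+1}=1$, it is given by $f-U^k=0$, where $f$ is the dehomogenized equation of $X_{n,d}$ and $U$ is a new variable. Thus, Lemma~\ref{lem:affine} applies.
\end{proof}

For complete intersections of codimension $c$, we replace the lines with $c$-dimensional affine spaces on which all the equations have degree at most one. From now on, $d_1,\ldots,d_c$ and $m$ are as in Theorem~\ref{thm:ci}, and the base field is $\QQ$. The next construction takes over the role of Construction~\ref{constr:matrix}.

\begin{construction}\label{constr:E}
Let $D\subseteq\TT^m$ be the set of points with pairwise distinct coordinates. Denote the points of $\Aff^{cm}$ by $y=(y_{ji})$, where $1\le j\le c$ and $1\le i\le m$. Define $E\subseteq D\times\Aff^{cm}$ by the $m-1$ equations
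\begin{equation}\label{eq:moments}
\sum_{i=1}^m y_{ji}\mu_i^l=0,\qquad 1\le j\le c,\quad 2\le l\le d_j-1 .
\end{equation}
Moreover, define $\beta\colon E\to\Aff^c$ by $\beta_j(\mu,y):=(d_j-1)\sum_iy_{ji}\mu_i$. Then every $(\mu,y)\in E$ satisfies
\begin{equation}\label{eq:linear2}
\sum_{i=1}^m y_{ji}(1+\mu_it)^{d_j-1}\ =\ \sum_{i=1}^my_{ji}+\beta_j(\mu,y)\,t,\qquad j=1,\ldots,c .
\end{equation}
\end{construction}

\begin{lemma}\label{lem:E}
In the setting of Construction~\ref{constr:E}, the following holds.
\begin{enumerate}
\item $E$ is a vector bundle over $D$, and $\beta$ is surjective on each fiber. In particular, $E$ is rational over $\QQ$.
\item The projection $E\to\Aff^{cm}$ is dominant.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $d_j-1\le m$. Thus, for $\mu\in D$, the vectors $(\mu_1^l,\ldots,\mu_m^l)$ with $l=1,\ldots,d_j-1$ are linearly independent by Vandermonde's formula. This gives~(i).

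For (ii), note that the $m-1$ equations~\eqref{eq:moments} are homogeneous in $\mu$. Hence, for each $y$, they have a solution $[\mu]\in\PP_{m-1}$. It suffices to show that, for general $y$, all these solutions satisfy $\mu\in D$. For a non-zero $\mu\notin D$, the number $e$ of distinct non-zero values among its coordinates satisfies $1\le e\le m-1$. The points $[\mu]$ with a given $e$ form a set of dimension $e-1$. For each of them, the linear system~\eqref{eq:moments} in $y$ has rank
$$
\sum_{j=1}^c\min(e,d_j-2)\ \ge\ \min(e,m-1)\ =\ e .
$$
So, the pairs $([\mu],y)$ with $\mu\notin D$ satisfying~\eqref{eq:moments} form a set of dimension at most $cm-1$, which cannot dominate $\Aff^{cm}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ci}]
Set $r:=N+1-c(c+1)m$, so that $r\ge c$ holds. We name the coordinates of $\PP_N$ as $T_{ki}$, $U_{jki}$ and $S_1,\ldots,S_r$, where $1\le j,k\le c$ and $1\le i\le m$. Choose general forms $G_j$ of degree $d_j$ over $\QQ$ in the variables $U$ and $S$, and set
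$$
X:=V(F_1,\ldots,F_c)\subseteq\PP_N,\qquad
F_j:=\sum_{k=1}^c\sum_{i=1}^mU_{jki}T_{ki}^{d_j-1}+G_j(U,S).
$$

\smallskip\noindent
\emph{Smoothness.} Let $\Lambda\subseteq\PP_N$ be the linear subspace on which all variables $U$ and $S$ vanish. At a point of $\Lambda$, some $T_{ki}$ is non-zero. There, the derivatives of $F_1,\ldots,F_c$ with respect to $U_{1ki},\ldots,U_{cki}$ form an invertible diagonal matrix. Over $\PP_N\setminus\Lambda$, the pairs consisting of a point and a tuple $(G_1,\ldots,G_c)$ such that all $F_j$ vanish at the point form an affine bundle, cut out by $c$ independent conditions. Generic smoothness, applied to the projection onto the space of tuples, shows that $X\setminus\Lambda$ is smooth of codimension $c$. Thus, $X$ is a smooth complete intersection. Being of positive dimension, it is geometrically connected and hence geometrically integral.

\smallskip\noindent
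\emph{The parametrization.} We write the points of $E^c$ as $(\mu,y)$, where the $k$-th component has the coordinates $\mu_{ki}$ and $y_{jki}$. Let $\beta_{jk}$ be the function $\beta_j$ on the $k$-th component. By Lemma~\ref{lem:E}~(i), the open set $E'\subseteq E^c$ where the matrix $(\beta_{jk})$ is invertible is non-empty. Hence
$$
Z'\ :=\ E'\times\TT^{cm}\times\Aff^r
$$
is rational over $\QQ$. For $(\mu,y,x,s)\in Z'$ and $t\in\Aff^c$, define $p(t)\in\Aff^{N+1}$ by
$$
T_{ki}=x_{ki}(1+\mu_{ki}t_k),\qquad U_{jki}=y_{jki}\,x_{ki}^{1-d_j},\qquad S=s .
$$
Then~\eqref{eq:linear2} yields
$$
F_j(p(t))\ =\ F_j(p(0))+\beta_{j1}t_1+\ldots+\beta_{jc}t_c,\qquad j=1,\ldots,c.
$$
Thus, there is precisely one $t$ with $p(t)\in\bar X$, and this defines a morphism $\varphi\colon Z'\to\bar X$ over $\QQ$.

\smallskip\noindent
\emph{Dominance.} By Lemma~\ref{lem:E}~(ii), the image of $E'$ in $\Aff^{c^2m}$ contains a dense open set $V$. Let $W\subseteq\bar X$ be the open set where all $T_{ki}$ are non-zero and the tuple of the values $U_{jki}T_{ki}^{d_j-1}$ lies in $V$. Every point of $W$ is of the form $p(0)$ for some point of $Z'$, and so it belongs to the image of $\varphi$.

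It remains to see that $W$ is non-empty. Take $y\in V$ and put $T_{ki}=1$, $U_{jki}=y_{jki}$ and $S_{c+1}=\ldots=S_r=0$. Then $F_1,\ldots,F_c$ become polynomials in $S_1,\ldots,S_c$ whose homogeneous parts of top degree are the $G_j(0,S_1,\ldots,S_c,0,\ldots,0)$. As the $G_j$ are general, these forms have only the trivial common zero. The $c$ homogenized equations have a solution in $\PP_c$, and it therefore lies in $\Aff^c$. This gives a point of~$W$. Hence $\varphi$ is dominant, and $X$ is unirational over $\QQ$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} R.~Beheshti and E.~Riedl, \emph{Linear subspaces of hypersurfaces}, Duke Math. J. \textbf{170} (2021), 2263--2288.

\bibitem{BS} R.~Beheshti and J.~Starr, \emph{Rational surfaces in index-one Fano hypersurfaces}, J. Algebraic Geom. \textbf{17} (2008), 255--274.

\bibitem{Ch} R.~Cheng, \emph{Unirationality of hypersurfaces via highly tangent lines}, preprint, 2025.

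\bibitem{CMM02} A.~Conte, M.~Marchisio and J.~P.~Murre, \emph{On unirationality of double covers of fixed degree and large dimension; a method of Ciliberto}, Algebraic geometry, de Gruyter, Berlin, 2002, 127--140.

\bibitem{CMM08} A.~Conte, M.~Marchisio and J.~P.~Murre, \emph{On the unirationality of the quintic hypersurface containing a $3$-dimensional linear space}, Atti Accad. Sci. Torino Cl. Sci. Fis. Mat. Natur. \textbf{142} (2008), 89--96.

\bibitem{dF} T.~de Fernex, \emph{Birationally rigid hypersurfaces}, Invent. Math. \textbf{192} (2013), 533--566; erratum, ibid. \textbf{203} (2016), 675--680.

\bibitem{Es} L.~Esser, \emph{Rational weighted projective hypersurfaces}, preprint, 2024.

\bibitem{HMP} J.~Harris, B.~Mazur and R.~Pandharipande, \emph{Hypersurfaces of low degree}, Duke Math. J. \textbf{95} (1998), 125--160.

\bibitem{IM} V.~A.~Iskovskikh and Yu.~I.~Manin, \emph{Three-dimensional quartics and counterexamples to the L\"uroth problem}, Mat. Sb. \textbf{86(128)} (1971), 140--166.

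\bibitem{Ko02} J.~Koll\'ar, \emph{Unirationality of cubic hypersurfaces}, J. Inst. Math. Jussieu \textbf{1} (2002), 467--476.

\bibitem{Ko08} J.~Koll\'ar, \emph{Is there a topological Bogomolov--Miyaoka--Yau inequality?}, Pure Appl. Math. Q. \textbf{4} (2008), 203--236.

\bibitem{Ma} M.~Marchisio, \emph{Unirational quartic hypersurfaces}, Boll. Unione Mat. Ital. Sez. B (8) \textbf{3} (2000), 301--314.

\bibitem{Mo} U.~Morin, \emph{Sull'unirazionalit\`a dell'ipersuperficie algebrica di qualunque ordine e dimensione sufficientemente alta}, Atti Secondo Congresso Un. Mat. Ital. (Bologna, 1940), Cremonese, Rome, 1942, 298--302.

\bibitem{PS} K.~H.~Paranjape and V.~Srinivas, \emph{Unirationality of the general complete intersection of small multidegree}, Flips and abundance for algebraic threefolds, Ast\'erisque \textbf{211} (1992), 241--248.

\bibitem{Ro} A.~A.~Roitman, \emph{Rational equivalence of zero-dimensional cycles}, Mat. Sb. \textbf{89(131)} (1972), 569--585.

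\bibitem{Se} B.~Segre, \emph{Variazione continua ed omotopia in geometria algebrica}, Ann. Mat. Pura Appl. (4) \textbf{50} (1960), 149--186.

\bibitem{Sh} T.~Shioda, \emph{An explicit algorithm for computing the Picard number of certain algebraic surfaces}, Amer. J. Math. \textbf{108} (1986), 415--432.

\end{thebibliography}

\end{document}
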